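# Randomization gives a cubic speedup in black-box convex optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that randomization can polynomially reduce the number of first-order oracle calls needed to minimize a Lipschitz convex function. On an explicit polytope, at fixed accuracy, the deterministic complexity is $\Theta(T)$ and the randomized complexity is $\Theta(T^{1/3})$. We prove that no geometry has a larger gap. A polynomial gap also occurs in the classical setting, where the feasible set is the unit ball of a norm on $\mathbb R^n$. There a randomized method with a noisy oracle beats mirror descent with every prox-function. These examples also disprove the conjecture that the fat-shattering dimension determines oracle complexity. In contrast, on the unit ball of any infinite-dimensional Banach space, mirror descent has the optimal convergence exponent, even among randomized methods.

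## 1. Introduction

### The model

Let $X$ be a real normed space with unit ball $B$ and dual unit ball $B^*$. Let $K\subseteq B$ be nonempty and convex. It is compact except in Theorem 4. We minimize over $K$ a convex $1$-Lipschitz function $f:X\to\mathbb R$. A query $x\in X$ returns $f(x)$ and a subgradient at $x$.

Let $D(\varepsilon)$ be the least worst-case number of queries with which a deterministic method finds $x\in K$ satisfying $f(x)-\inf_K f\le\varepsilon$. Let $R(\varepsilon)$ be the same quantity for randomized methods that succeed with probability at least $2/3$ on every instance. Throughout, $0<\varepsilon\le1$, and $c,C$ are positive absolute constants.

Our lower bounds hold even if the oracle returns the whole germ of $f$ at $x$. Our randomized upper bounds hold even with a *stochastic oracle*, which returns only a random vector in $B^*$ whose mean is a subgradient.

The *fat-shattering dimension* $\mathrm{fat}_\alpha$ is the largest $m$ for which there are $g_1,\dots,g_m\in B^*$ and reals $c_1,\dots,c_m$ with the following property: for every $s\in\{\pm1\}^m$, some $y\in K$ satisfies $s_i(\langle g_i,y\rangle-c_i)\ge\alpha/2$ for all $i$. Its sequential version $\mathrm{sfat}_\alpha$ allows $g_i,c_i$ to depend on $s_1,\dots,s_{i-1}$.

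### What was known

The standard tools for a general norm are mirror descent [NY] and its variant, dual averaging. Given a prox-function $d$ on $B$ with range $A(d)$ and strong convexity constant $\mu(d)$, they use $O\big(A(d)/(\mu(d)\varepsilon^2)\big)$ calls to an exact or stochastic oracle. This estimate underlies the multistage methods of Juditsky and Nesterov [JN], who prove a matching lower bound in the Euclidean case. This leaves two basic questions. Is mirror descent, with the best prox-function, optimal in every geometry? Can randomization help?

- For $\ell_p$ balls, randomization does not help. This goes back to Nemirovski and Yudin [NY], and the remaining gaps were closed by Braun, Guzmán and Pokutta [BGP].
- For $\ell_p$ balls with $\ell_q$-Lipschitz objectives, the complexity was recently determined up to logarithms by Bullins, Guzmán, Martínez-Rubio and Molina [BGMM]. Martínez-Rubio and Guzmán [MG] proved matching randomized lower bounds.
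- Mirror descent is nearly optimal in general geometries for *online* optimization [SST]. For ordinary optimization, Sridharan [S, Chapter 9] obtained near-optimality under additional assumptions.
- In general geometries, the known lower bound is in terms of $\mathrm{fat}$ [SS], and the known upper bound is in terms of $\mathrm{sfat}$ [BGMM]. Sridharan [S, §10.1.2, Q3] raised the conjecture that $\mathrm{fat}$ determines the complexity. The results of [BGMM] support it.

Randomization is known to help in other oracle models, such as finite sums [WS]. To my knowledge, no polynomial separation between $D$ and $R$ was known.

### New results

**Theorem 1 (cubic separation).** For every $T\ge1$ there is an explicit polytope $K_T$ in a finite-dimensional $\ell_\infty$ space such that
$$D(1/8)\ge T,\qquad D(\varepsilon)\le CT\varepsilon^{-2},\qquad R(\varepsilon)\le C\,T^{1/3}\varepsilon^{-11/3}.$$

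**Theorem 2 (the cubic gap is the largest possible).** For every norm, every $K$, and $0<\varepsilon,\alpha\le 1$,
$$D(\varepsilon)\le C\varepsilon^{-2}\big(R(\varepsilon/16)+1\big)^3,\qquad \mathrm{sfat}_\alpha\le C\alpha^{-2}\big(R(\alpha/8)+1\big)^3 .$$

Thus on $K_T$, for every fixed $\varepsilon\le1/128$, we have $D(\varepsilon)=\Theta(T)$ and $R(\varepsilon)=\Theta(T^{1/3})$, with no logarithmic factors.

The polytope $K_T$ is not a unit ball, and its dimension is exponentially large. Neither feature is needed for a polynomial separation.

**Theorem 3 (separation on unit balls).** Let $n\ge C$ and $(\log n)^{-1/2}\le\theta\le1/4$. There is a norm on $\mathbb R^n$ for which, with $K=B$,
$$D(1/15)\ge \frac{c\,n^{1/2-\theta}}{\sqrt{\log n}},\qquad R(\varepsilon)\le n^{1/3}(C/\varepsilon)^{3/\theta},\qquad \mathrm{fat}_\varepsilon\le (C/\varepsilon)^{2/\theta}.$$

Take $\theta=(\log n)^{-1/2}$ and fix $\varepsilon\le 1/15$. Mirror descent and dual averaging then need $n^{1/2-o(1)}$ exact queries, whatever the prox-function and step sizes. A randomized method needs only $n^{1/3+o(1)}$ noisy queries.

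Next take $\theta$ fixed. Then $\mathrm{fat}_\varepsilon$ is bounded independently of $n$ at every scale. But $D(1/15)$ grows polynomially in $n$, and by Theorem 2 so does $R(1/240)$. So the fat-shattering conjecture is false, even for unit balls, for randomized methods, and up to factors polylogarithmic in $n$.

The last theorem gives the sense in which mirror descent is universally optimal.

**Theorem 4 (the exponent on a Banach ball).** Let $X$ be a Banach space, $K=B$ and $q\ge2$. Suppose $R(\varepsilon)=O(\varepsilon^{-q})$. Then for every $q'>q$, $X$ has an equivalent norm with modulus of convexity of power type $q'$. Consequently, deterministic mirror descent needs only $O(\varepsilon^{-q'})$ queries.

In infinite dimension $q<2$ is impossible, by Dvoretzky's theorem and the Euclidean lower bound. For sets other than the unit ball, randomization can change the exponent itself.

**Corollary 5.** For every $q>2$ there is a compact convex set in $c_0$ with $D(\varepsilon)=\Omega(\varepsilon^{-q})$ and $R(\varepsilon)=O(\varepsilon^{-q/3-3})$ as $\varepsilon\to0$.

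### The idea

Random smoothing combined with acceleration reduces the number of *parallel rounds* in nonsmooth optimization [DBW, BJLLS, CGJS]. The exponent $1/3$ appears in that literature from Nemirovski [N] onward. In those results each round costs many queries.

However, an accelerated method only needs gradients that are accurate as linear functions on $K$, as d'Aspremont observed [A]. Estimating such a gradient is a problem about independent samples, and it can be far easier than the sequential problem a deterministic method faces. We construct geometries in which a constant number of samples per round suffices.

## 2. The randomized method

In this section $X=\mathbb R^n$, and $|\cdot|$ is the Euclidean norm. With independent uniform signs $s_i$, define
$$r_m=\sup_{g_1,\dots,g_m\in B^*}\ \mathbb E\sup_{y\in K}\Big|\frac1m\sum_{i=1}^m s_i\langle g_i,y\rangle\Big| .$$
If $m\le\mathrm{fat}_\alpha$, then comparing the points that realize $s$ and $-s$ gives
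$$r_m\ge\alpha/2.\tag{1}$$

Let $\xi$ be a random vector whose density $p$ satisfies
$$\|p(\cdot-h)-p\|_{L^1}\le |h|/\sigma\quad\text{for all }h.\tag{2}$$
This holds if the coordinates of $\xi$ are independent, each with a $C^1$ density of Fisher information $\sigma^{-2}$. Indeed, the coordinate scores are then independent and centered, so Cauchy–Schwarz gives $\int|\langle\nabla p,h\rangle|\le|h|/\sigma$. We use two cases:

- Gaussian coordinates of variance $\sigma^2$;
- coordinates with density $\eta^{-1}\cos^2(\pi t/(2\eta))$ on $[-\eta,\eta]$, for which $\sigma=\eta/\pi$ and $\|\xi\|_\infty\le\eta$.

**The method.** Choose $x_0=u_0\in K$. For $k=1,\dots,N$, let $\tau_k=2/(k+1)$ and perform these steps.

1. Set $z_k=(1-\tau_k)x_{k-1}+\tau_ku_{k-1}$.
2. Let $\hat g_k$ be the average of the subgradients returned at $m$ independent points distributed as $z_k+\xi$.
3. Let $u_k$ be the Euclidean projection of $u_{k-1}-\lambda k\hat g_k$ onto $K$.
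4. Set $x_k=(1-\tau_k)x_{k-1}+\tau_ku_k$.

**Proposition 6.** Suppose $K$ has Euclidean diameter at most $\rho$. For a suitable $\lambda>0$, the method makes $Nm$ queries and satisfies
$$\mathbb Ef(x_N)-\min_Kf\le\frac{13(\rho/\sigma)^{2/3}}N+4r_m+2\,\mathbb E\|\xi\| .$$

*Proof.* The function $F(x)=\mathbb Ef(x+\xi)$ is convex, and $|F-f|\le\mathbb E\|\xi\|$. Its gradient is $\nabla F(x)=\int\nabla f(z)p(z-x)\,dz$. By (2),
$$\|\nabla F(x)-\nabla F(x')\|_*\le|x-x'|/\sigma.\tag{3}$$

Put $A_k=k(k+1)/2$, so that $A_kx_k=A_{k-1}x_{k-1}+ku_k$. Fix $y\in K$. By convexity,
$$A_kF(x_k)-A_{k-1}F(x_{k-1})-kF(y)\le\big\langle\nabla F(x_k),A_{k-1}(x_k-x_{k-1})+k(x_k-y)\big\rangle .$$
The right side equals $k\langle\nabla F(x_k),u_k-y\rangle$. Summing, as in [C], gives
$$A_N\big(F(x_N)-F(y)\big)\le\sum_{k=1}^N k\langle\nabla F(x_k),u_k-y\rangle.\tag{4}$$
We split $\nabla F(x_k)$ into $\hat g_k$, $\ \nabla F(x_k)-\nabla F(z_k)$, and $\nabla F(z_k)-\hat g_k$.

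*First part.* For all $u\in K$, the projection satisfies
$$\lambda k\langle\hat g_k,u_k-u\rangle\le\tfrac12\big(|u_{k-1}-u|^2-|u_k-u|^2-|u_k-u_{k-1}|^2\big).\tag{5}$$
Taking $u=y$ shows that the first part contributes at most $\rho^2/(2\lambda)$ to (4).

*Second part.* Take $u=u_{k-1}$ in (5). Since $\hat g_k\in B^*$ and $K\subseteq B$,
$$|u_k-u_{k-1}|^2\le\lambda k\langle\hat g_k,u_{k-1}-u_k\rangle\le2\lambda k .$$
Hence $|x_k-z_k|\le\tau_k\sqrt{2\lambda k}$. By (3) and $\|u_k-y\|\le2$, the second part contributes at most $4N\sqrt{2\lambda N}/\sigma$.

*Third part.* Given the past, $\hat g_k$ is an average of $m$ independent vectors in $B^*$ with mean $\nabla F(z_k)$. This also holds for a stochastic oracle. Symmetrization gives
$$\mathbb E\sup_{u,u'\in K}\langle\nabla F(z_k)-\hat g_k,u-u'\rangle\le4r_m .$$
The supremum covers the dependence of $u_k$ on $\hat g_k$. So the third part contributes at most $4A_Nr_m$ in expectation.

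Since $A_N\ge N^2/2$, we obtain
$$\mathbb EF(x_N)-F(y)\le\frac{\rho^2}{\lambda N^2}+\frac8\sigma\sqrt{\frac{2\lambda}N}+4r_m .$$
Choose $\lambda=\rho^{4/3}\sigma^{2/3}/N$ and use $1+8\sqrt2<13$. ∎

By Markov's inequality, expected error $\varepsilon/3$ suffices for a bound on $R(\varepsilon)$.

## 3. Two standard lemmas

The first lemma is the max-of-affine-functions construction of [NY, N].

**Lemma 7.** Fix $\delta>0$ and a deterministic method making $k-1$ queries. Let $\ell_1,\dots,\ell_k$ be affine functions with slopes in $B^*$, and put $f_i=\max_{t\le i}(\ell_t-3t\delta)$. Answer the $i$-th query $x_i$ according to $f_i$, and call the output $x_k$. Suppose that

- $|\ell_t(x_i)|\le\delta$ whenever $i\le t$;
- some $y\in K$ satisfies $\ell_t(y)\le-\beta$ for all $t$.

Then the error of the method on $f_k$ exceeds $\beta-3k\delta$.

*Proof.* For $t>i$ we have $\ell_t(x_i)-3t\delta\le-3i\delta-2\delta<\ell_i(x_i)-3i\delta$. So $f_k=f_i$ near $x_i$, and $x_1,\dots,x_k$ is the true trajectory on $f_k$. Finally, $f_k(x_k)\ge-(3k+1)\delta$ and $f_k(y)\le-\beta-3\delta$. ∎

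**Lemma 8.** A method with accuracy $\varepsilon/2$ yields a method that makes no more queries, queries only in $7B$, and has accuracy $\varepsilon$ on all convex $1$-Lipschitz $h$ with $|h(0)|\le2$. This holds for both deterministic and randomized methods.

*Proof.* Run the given method on $f(x)=\frac12\max\{h(x),\,2\|x\|-5\}$. This function is convex and $1$-Lipschitz, and it equals $h/2$ on $B$. Outside $7B$ it equals $\|x\|-5/2$, so queries there need no access to $h$. ∎

For randomized lower bounds, we give a finitely supported distribution of objectives on which every deterministic method fails with probability greater than $1/3$. Averaging over the random seed then gives the bound on $R$.

## 4. Proof of Theorem 1

Take a rooted tree of depth $T$ in which every internal node has $(84T)^T+1$ children. Let $V$ be its set of non-root nodes. Write $v\preceq\omega$ if $v$ lies on the path from the root to the leaf $\omega$. In $\ell_\infty(V)$, define
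$$y_\omega(v)=\mathbf 1[v\preceq\omega],\qquad K_T=\operatorname{conv}\{y_\omega:\omega\text{ a leaf}\}.$$
This is the polytope of unit flows from the root to the leaves. Its Euclidean diameter is at most $\sqrt{2T}$. Subgradients satisfy $|g|\le\|g\|_1\le1$, so the projected subgradient method gives $D(\varepsilon)\le CT\varepsilon^{-2}$.

**Deterministic lower bound.** Consider a method making $T-1$ queries in $7B$, and call its output $x_T$. Put $\delta=1/(12T)$ and let $v_0$ be the root.

Suppose $x_1,\dots,x_t$ and $v_{t-1}$ have been determined. Divide $[-7,7]$ into $84T$ intervals of length $2\delta$. By the pigeonhole principle, $v_{t-1}$ has distinct children $v_t,v_t'$ with
$$|x_i(v_t)-x_i(v_t')|\le2\delta\qquad\text{for all }i\le t.$$
Set $\ell_t(x)=\frac12\big(x(v_t')-x(v_t)\big)$ and answer as in Lemma 7.

For the leaf $\omega=v_T$, we have $\ell_t(y_\omega)=-1/2$ for every $t$. By Lemma 7 the error exceeds $1/4$. Lemma 8 gives $D(1/8)\ge T$.

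**Randomized upper bound.** We claim that
$$r_m\le4/\sqrt m.\tag{6}$$
By convexity and symmetry, it suffices to let the $g_i$ be coordinate functionals, at nodes $v_1,\dots,v_m$, and to let $y$ range over the $y_\omega$.

Number the leaves from left to right. The leaves below $v_i$ form an interval $(a_i,b_i]$. Hence
$$\sum_is_iy_\omega(v_i)=\sum_is_i\mathbf 1[\omega\le b_i]-\sum_is_i\mathbf 1[\omega\le a_i].$$
Each sum on the right is a partial sum of the signs, in an order that does not depend on $\omega$. By Doob's inequality, its largest absolute value has expectation at most $2\sqrt m$. This proves (6).

Apply Proposition 6 with the bounded noise and
$$\eta=c\varepsilon,\qquad m=\lceil C\varepsilon^{-2}\rceil,\qquad N=\lceil CT^{1/3}\varepsilon^{-5/3}\rceil .$$
This gives $R(\varepsilon)\le CT^{1/3}\varepsilon^{-11/3}$. ∎

A binary subtree shows that $\mathrm{sfat}_1\ge T$ for $K_T$. So the exponent $3$ is sharp in both inequalities of Theorem 2.

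**Proof of Corollary 5.** Put $T_j=\lceil2^{qj}\rceil$. Let $K=\prod_{j\ge0}2^{-j}K_{T_j}$, with the factors on disjoint blocks of coordinates of $c_0$. This set is compact. Objectives of the form $2^{-j}h(2^jx^{(j)})$, which depend only on block $j$, show that $D(2^{-j}/8)\ge T_j$.

For the upper bound, keep only the blocks with $2^{-j}\ge c\varepsilon$, and fill the other blocks of the output with arbitrary feasible points. This costs at most $2c\varepsilon$ in accuracy. The truncated set has $\rho^2=O(\varepsilon^{2-q})$, and (6) gives $r_m\le8/\sqrt m$. Proposition 6 then requires $O(\rho^{2/3}\varepsilon^{-11/3})=O(\varepsilon^{-q/3-3})$ queries. ∎

## 5. Proof of Theorem 2

An *$\alpha$-chain of length $T$* is a martingale difference sequence $\ell_1,\dots,\ell_T$ of affine functions, on a finite probability space, such that at every outcome:

- each $\ell_t$ has slope in $B^*$ and $|\ell_t(0)|\le1$;
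- some $y\in K$ satisfies $\ell_t(y)\le-\alpha$ for all $t$.

A sequentially $\alpha$-shattered tree gives an $\alpha/2$-chain of the same length. Indeed, take $\ell_t=-s_t(\langle g_t,\cdot\rangle-c_t)$ with uniform signs; shattering forces $|c_t|\le1$. Both inequalities of Theorem 2 therefore follow from the next two lemmas.

**Lemma 9.** If $D(\varepsilon)>T\ge1$, there is an $\varepsilon/4$-chain of length $T$.

*Proof.* We use a recursion in the style of Littlestone [L]. Call $S\subseteq K$ *$0$-deep* if it is nonempty. Call it *$(t+1)$-deep* if for every $x\in K$ there is $g\in B^*$ such that
$$S\cap\{y:\langle g,y-x\rangle\le-\varepsilon\}$$
is $t$-deep.

Suppose $K$ is not $T$-deep. Start from $S=K$. When $S$ is not $(t+1)$-deep, query a point $x$ that witnesses this, and cut $S$ using the returned subgradient. The new set is not $t$-deep, so after $T$ queries it is empty. A minimizer $x^*$ was therefore removed at some query $x$, where
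$$f(x)-f(x^*)\le\langle g,x-x^*\rangle<\varepsilon .$$
Returning the best query would give $D(\varepsilon)\le T$. Hence $K$ is $T$-deep.

Now let $S$ be $(t+1)$-deep. For each $x\in K$, choose $l_x=\langle g_x,\cdot-x\rangle$ such that $S\cap\{l_x\le-\varepsilon\}$ is $t$-deep. Finitely many of the open sets $\{l_x>-\varepsilon/2\}$ cover $K$. By the minimax theorem, some convex combination $\bar l$ of these functions satisfies $\bar l\ge-\varepsilon/2$ on $K$.

Draw $l$ according to the weights of this combination. Put $\ell=(l-\bar l)/2$ and replace $S$ by $S\cap\{l\le-\varepsilon\}$. Then $\ell$ has conditional mean zero, slope in $B^*$, and $|\ell(0)|\le1$. Moreover, $\ell\le-\varepsilon/4$ on the new set. Starting from $K$, repeat this $T$ times and take $y$ in the final set, which is nonempty. ∎

**Lemma 10.** Let $0<\alpha\le1$ and $N\ge 0$. If there is an $\alpha$-chain of length at least $C(N+1)^3/\alpha^2$, then $R(\alpha/4)>N$.

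*Proof.* Put
$$M=2N+3,\qquad\delta=\frac{\alpha}{4M},\qquad b=\lceil512/\delta^2\rceil .$$
Divide the first $Mb$ terms of the chain into $M$ consecutive blocks of length $b$. Let $h_j$ be the average of block $j$, and let $\mathcal F_j$ be the $\sigma$-field at its end. For $j>M$, put $h_j=0$ and $\mathcal F_j=\mathcal F_M$. Define
$$f_i=\max_{j\le\min(i,M)}(h_j-j\delta),\qquad f=f_M.$$
Then $|f(0)|\le2$ and $\min_Kf\le-\alpha$.

Fix a deterministic method with queries $x_1,\dots,x_N\in7B$ and output $x_{N+1}$, and run it on $f$. Set $i_0=0$. Let $i_k$ be the largest $j$ for which
$$h_j(x_k)-j\delta\ \ge\ h_{i_{k-1}+1}(x_k)-(i_{k-1}+1)\delta .$$
Then $f=f_{i_k}$ near $x_k$. Put $d_k=i_k-i_{k-1}-1\ge0$, the number of blocks that query $k$ skips.

Fix a possible value $d\in\mathbb Z_{\ge0}^N$ of this sequence. It determines the indices $i_k$. Let $x_k^d$ be the points the method generates when its $l$-th query is answered according to $f_{i_l}$, for each $l$. Then $x_k^d$ is $\mathcal F_{i_{k-1}}$-measurable.

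If the actual sequence is $d$, then $x_k=x_k^d$ for all $k$, and each of the events
$$E_k=\big\{h_{i_k}(x_k^d)-h_{i_{k-1}+1}(x_k^d)\ge d_k\delta\big\}\in\mathcal F_{i_k}$$
occurs. For $d_k\ge1$, the difference in this event is a sum of at most $2b$ martingale differences, each bounded by $8/b$. Azuma's inequality gives
$$\mathbb P(E_k\mid\mathcal F_{i_{k-1}})\le e^{-bd_k^2\delta^2/256}\le4^{-d_k}.$$
This bound is trivial for $d_k=0$. So the sequence $d$ has probability at most $4^{-\sum_k d_k}$. Summing over $d$ gives $\mathbb E\,2^{\sum_k d_k}\le2^N$, and hence
$$\mathbb P(i_N\ge M)\le2^{2N-M}=1/8 .$$

For each fixed $d$, Azuma's inequality also gives
$$\mathbb P\big(h_{i_N+1}(x_{N+1}^d)\le-M\delta\ \big|\ \mathcal F_{i_N}\big)\le e^{-bM^2\delta^2/128}\le e^{-4M^2}.$$
Intersect this event with $E_1\cap\dots\cap E_N$ and sum over $d$. For the actual run, we get
$$\mathbb P\big(h_{i_N+1}(x_{N+1})\le-M\delta\big)\le(4/3)^Ne^{-4M^2}\le1/8 .$$

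So with probability at least $3/4$ we have $f(x_{N+1})>-2M\delta=-\alpha/2$, and the error exceeds $\alpha/2$. Apply Lemma 8. ∎

## 6. Proof of Theorem 3

We place a tree in $\mathbb R^n$ and build a unit ball that contains both its paths and typical Gaussian noise. The difficulty is to keep $r_m$ small for the whole ball.

We use two theorems of James: nonreflexive spaces of type 2 exist [J2], and every nonreflexive space contains a triangular system [J1]. Together they give the following.

**Fact.** There are a Banach space $Z$, a constant $C_Z\ge1$, and sequences $(z_i)_{i\ge1}$ and $(z_j^*)_{j\ge1}$ in the unit balls of $Z$ and $Z^*$, such that $z_j^*(z_i)=\frac12\mathbf 1[j\le i]$ and
$$\mathbb E\Big\|\sum_is_iw_i\Big\|^2\le C_Z^2\sum_i\|w_i\|^2\quad\text{for all finite families }(w_i)\subset Z.$$

Put
$$\nu=n^{-\theta},\qquad T=\big\lfloor\nu\sqrt{n/(6\log n)}\big\rfloor .$$
For $n\ge C$ we have $T\ge2$, $\ \nu\le1/4$, $\ 4T/\sqrt n\le1/4$ and $32+4T\le n$.

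### Step 1: a tree in $\mathbb R^n$

Take the $n$-ary tree of depth $T$. At each internal node, independently, assign to its children the vectors of a uniformly random orthonormal basis. Write $g_v$ for the vector at $v$. For a leaf $\omega$, put $y_\omega=\sum_{v\preceq\omega}g_v$.

Fix $v$ and $\omega$. At most one summand of $y_\omega$ comes from the basis containing $g_v$, and that basis contributes exactly $\mathbf 1[v\preceq\omega]$ to $\langle g_v,y_\omega\rangle$. Given $g_v$, the other contributions are independent, centered and subgaussian with variance proxy $1/n$. Their sum exceeds $\nu$ in absolute value with probability at most $2e^{-n\nu^2/(2T)}\le2n^{-3T}$.

There are at most $2n^{2T}$ pairs $(v,\omega)$. So we can fix the bases so that
$$\big|\langle g_v,y_\omega\rangle-\mathbf 1[v\preceq\omega]\big|\le\nu\quad\text{for all }v,\omega.\tag{7}$$
Summing along a path gives $|y_\omega|^2\le2T$. Define also
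$$\Xi=\big\{x:\ |x|\le\sqrt{2T},\ \ \max_v|\langle g_v,x\rangle|\le\nu\big\}.$$

### Step 2: the norm

Number the leaves $1,\dots,n^T$ from left to right. Let $\mathcal A$ be the disjoint union of the set of leaves and $\Xi$. To each $a\in\mathcal A$ attach a point $x_a\in\mathbb R^n$ and a functional $\psi_a\in Z^*$:
$$(x_a,\psi_a)=(y_\omega,z_\omega^*)\ \text{ if }a=\omega\text{ is a leaf},\qquad(x_a,\psi_a)=(a,0)\ \text{ if }a\in\Xi .$$

Equip $W=Z\times\mathbb R^n$ with the norm $\|(z,u)\|_W^2=2\|z\|^2+4T|u|^2$. It has type 2 with constant $C_Z$. The map
$$J:W\to\ell_\infty(\mathcal A),\qquad J(z,u)(a)=\psi_a(z)+\langle u,x_a\rangle,$$
has norm at most $1$. On its range we use the real interpolation norm of Lions and Peetre:
$$k_t(\phi)^2=\inf_{w\in W}\big(\|\phi-Jw\|_\infty^2+t^2\|w\|_W^2\big),\qquad\|\phi\|_\theta^2=4\theta\int_0^\infty t^{-2\theta}k_t(\phi)^2\,\frac{dt}t .$$

For $t\ge1$ we have $k_t(\phi)^2\ge\frac12\|\phi\|_\infty^2$. For all $t$ we have $k_t(Jw)\le\min\{\|Jw\|_\infty,\,t\|w\|_W\}$. Integrating these bounds gives
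$$\|Jw\|_\infty\le\|Jw\|_\theta\le2\,\|Jw\|_\infty^{1-\theta}\,\|w\|_W^\theta.\tag{8}$$

Define $\|g\|_*=\|J(0,g)\|_\theta$ for $g\in\mathbb R^n$. This is a norm, because $\Xi$ has nonempty interior. Let $\|\cdot\|$ be its dual norm, with unit ball $B$.

### Step 3: properties of the norm

**(a) $B$ contains $\Xi$ and every $y_\omega$.** By (8), $|\langle g,x_a\rangle|\le\|g\|_*$ for all $g$ and $a$.

**(b) $\|g\|_*\le4\sqrt T\,|g|$ for all $g$.** This follows from (8) and $\|(0,g)\|_W=2\sqrt T|g|$. By duality, $B$ has Euclidean diameter at most $8\sqrt T$.

**(c) $\|g_v\|_*\le6$ for every node $v$.** Let the leaves below $v$ form the interval $(i',i]$. Put $\bar z=2(z_i-z_{i'})$, with $z_0=0$. Then $\|\bar z\|\le4$ and $z_\omega^*(\bar z)=\mathbf 1[v\preceq\omega]$. Decompose
$$J(0,g_v)=J(\bar z,0)+J(-\bar z,g_v).$$
The first function has supremum norm at most $1$. The second has supremum norm at most $\nu$, by (7) and the definition of $\Xi$. Also $\|(-\bar z,g_v)\|_W^2\le32+4T\le n$. So (8) gives
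$$\|g_v\|_*\le2(4\sqrt2)^\theta+2n^{-\theta(1-\theta)+\theta/2}\le6 .$$

**(d) $r_m\le(C_Z^2/m)^{\theta/2}$ for $K=B$.** Use the triangle inequality in $\ell_\infty(\mathcal A)$ and type 2 in $W$. For any $\phi_1,\dots,\phi_m\in JW$, they give
$$\mathbb E\,k_t\Big(\sum_is_i\phi_i\Big)^2\le m\sum_ik_{tC_Z/\sqrt m}(\phi_i)^2 .$$
Integrating and changing variables,
$$\mathbb E\Big\|\sum_is_i\phi_i\Big\|_\theta^2\le m\,(C_Z^2/m)^\theta\sum_i\|\phi_i\|_\theta^2 .$$
This proves (d). By (1), it also proves the bound on $\mathrm{fat}_\varepsilon$.

### Step 4: deterministic lower bound

Consider a method making $T-1$ queries, with output $x_T$. Let $v_0$ be the root. Given $x_1,\dots,x_t$, let $P_t$ be the orthogonal projection onto their span.

The children of $v_{t-1}$ carry an orthonormal basis. So one of them, $v_t$, satisfies $|P_tg_{v_t}|^2\le T/n$. By (b), $\|P_tg_{v_t}\|_*\le4T/\sqrt n\le1/4$. Define
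$$\ell_t(x)=-\tfrac17\langle g_{v_t}-P_tg_{v_t},\,x\rangle .$$
Its slope is in $B^*$ by (c), and it vanishes at $x_1,\dots,x_t$. For $\omega=v_T$, (7) and (a) give
$$\ell_t(y_\omega)\le-\tfrac17\big(1-\tfrac14-\tfrac14\big)=-\tfrac1{14}.$$
Lemma 7, with $\delta$ small enough, gives $D(1/15)\ge T$.

### Step 5: randomized upper bound

Let $\zeta\sim\mathcal N(0,(T/n)I)$. There are at most $2n^T$ nodes. By (a) and the usual bound for a maximum of Gaussians,
$$\mathbb E\|\zeta\|\le\frac{\mathbb E|\zeta|}{\sqrt{2T}}+\frac{\mathbb E\max_v|\langle g_v,\zeta\rangle|}\nu\le\frac1{\sqrt2}+\frac1\nu\sqrt{\frac{2T\log(4n^T)}n}\le2 .$$

Apply Proposition 6 with $\xi=\eta\zeta$ and $\eta=c\varepsilon$. Then $\sigma=\eta\sqrt{T/n}$, so (b) gives $\rho/\sigma\le8\sqrt n/\eta$. By (d), it suffices to take
$$N=\lceil Cn^{1/3}\varepsilon^{-5/3}\rceil,\qquad m=\lceil(C/\varepsilon)^{2/\theta}\rceil .$$
This proves the bound on $R(\varepsilon)$. ∎

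**Remark (feasible queries).** Neither separation depends on querying outside the feasible set.

In Theorem 3, run the method on $(1-\eta)B$, at an extra error of $\eta$. A query then lies in $B$ whenever $\zeta\in\Xi$, and $\mathbb P(\zeta\notin\Xi)\le e^{-n/8}+4n^{-2T}$. For fixed $\varepsilon$, aborting when $\zeta\notin\Xi$ adds only $o(1)$ to the failure probability.

In Theorem 1, replace $K_T$ by $K'=K_T+[-\eta,\eta]^V$. All queries become feasible, and the optimum changes by at most $\eta$. The adversary of Section 4 still works, because $K_T\subseteq K'\subseteq7B$.

## 7. Proof of Theorem 4

Assume $X\ne\{0\}$. Let $a(T)$ be the supremum of $\big(\mathbb E\|\sum_{t\le T}g_t\|_*^2\big)^{1/2}$ over $B^*$-valued martingale difference sequences on finite probability spaces. Then $1\le a(T)\le T$.

We use a theorem of Pisier [P, §3]: if $a(T)=O(T^{1/p})$ with $1<p\le2$, then for every $1<p'<p$ the space $X^*$ has an equivalent norm with modulus of smoothness of power type $p'$. By duality, $X$ then has an equivalent norm with modulus of convexity of power type $q'=p'/(p'-1)$. Mirror descent with the $q'$-th power of this norm needs $O(\varepsilon^{-q'})$ queries [NY, SST].

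It therefore suffices to prove
$$\gamma:=\limsup_{T\to\infty}\frac{\log a(T)}{\log T}\le1-\frac1q .$$
Suppose not. Then $1/2<\gamma\le1$. We cut a nearly extremal martingale into blocks of length $b$. The natural scale of a block sum is $b^\gamma$, while its value at any previously chosen point is only of order $b^{1/2}$. So normalized blocks are almost invisible to earlier queries.

Let $T\to\infty$ along a sequence with $a(T)=T^{\gamma+o(1)}$. Put
$$M=\lceil T^{(2\gamma-1)/10}\rceil,\qquad b=\lceil T/M\rceil,\qquad r=\lceil2\log_2T\rceil,$$
$$L=\max\{b^\gamma,\ r(2a(b)+1)\}=b^\gamma T^{o(1)} .$$
Choose $(g_t)$ whose sum $S$ satisfies $\mathbb E\|S\|_*^2\ge a(T)^2/2$. Since $\|S\|_*\le T$,
$$\mathbb P\big(\|S\|_*>a(T)/2\big)\ge1/(4T^2).$$
Pad the sequence with zeros and divide it into $M$ blocks of length $b$. Let $h_j$ be the sum of block $j$, divided by $L$.

**The blocks lie in $B^*$ with high probability.** Start at any stopping time within a block. By Chebyshev's inequality for the stopped martingale, the conditional probability of moving farther than $2a(b)$ before the block ends is at most $1/4$. The first such move has length at most $2a(b)+1$. A block sum of norm greater than $L$ requires at least $r$ successive moves of this kind. Hence $\mathbb P(\|h_j\|_*>1)\le4^{-r}\le T^{-4}$.

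**Many blocks are negative at one point.** For large $T$, with probability at least $1/(8T^2)$, all $h_j$ lie in $B^*$ and some $y\in B$ satisfies
$$-\sum_j\langle h_j,y\rangle\ge\frac{a(T)}{2L}.$$
Put
$$A=\frac{a(T)}{2L\sum_{k\le M}1/k}=M^{\gamma+o(1)} .$$
On this event there is a $k\le M$ such that the $k$-th largest of the numbers $-\langle h_j,y\rangle$ is at least $A/k$. Otherwise their sum would be too small.

By the pigeonhole principle over subsets, we can fix indices $j_1<\dots<j_k$ and an event $E$, with $\mathbb P(E)\ge2^{-M}/(8T^2)$, on which the following holds. The functionals $\ell_t=h_{j_t}$ lie in $B^*$, and some $y\in B$ satisfies $\ell_t(y)\le-\beta$ for all $t\le k$, where $\beta=A/k\le1$.

**These blocks give a hard instance.** Put $\delta=\beta/(6k)$. For large $T$ we have $\delta\ge M^{-2}$ and $b^{2\gamma-1}\ge M^8$.

Take any deterministic method making $k-1$ queries in $7B$, and generate $x_1,\dots,x_k$ as in Lemma 7. Extend the method arbitrarily to the inadmissible answers that may occur outside $E$. The point $x_i$ is determined before block $j_i$ begins. For $i\le t$, Azuma's inequality gives
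$$\mathbb P\big(|\ell_t(x_i)|>\delta\big)\le2\exp\Big(-\frac{\delta^2L^2}{98\,b}\Big)\le2e^{-M^4/98}.$$
The sum of these probabilities is $o(\mathbb P(E))$, uniformly over methods.

Conditionally on $E$, Lemma 7 therefore gives error greater than $\beta/2$ with probability $1-o(1)$. By Lemma 8,
$$k\le R(\beta/4)=O\big((k/A)^q\big).$$
Hence $A^q=O(k^{q-1})=O(M^{q-1})$. Since $A=M^{\gamma+o(1)}$, we get $\gamma\le1-1/q$, a contradiction. ∎

## 8. What remains open

Theorems 1 and 2 determine the largest gain from randomization at fixed accuracy, up to a constant factor in the accuracy. The powers of $\varepsilon$ in them have not been optimized. For unit balls, Theorems 2 and 3 place the largest separation exponent between $3/2$ and $3$, and its exact value is open.
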